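\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}

\title[Transverse expansion along the Julia filtration]{Transverse expansion along the Julia filtration for endomorphisms of $\mathbb{CP}^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\pk}{{\mathbb{P}^k}}
\newcommand{\e}{\varepsilon}
\newcommand{\cv}{\rightarrow}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\bra}[1]{\left\langle #1\right\rangle}
\newcommand{\m}{{\bf M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
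\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic endomorphism of $\mathbb{CP}^k$ of degree $d\geq 2$, with Green current $T$, and let $J_q=\supp(T^q)$. We prove Dujardin's conjecture on Fatou directions for every $q$, in a strong form. At a generic point of $J_q\setminus J_{q+1}$ the Fatou directions form a subspace of codimension exactly $q$, and $df^n$ expands every other vector by at least $n^{-\gamma}d^{n/2}$ for all large $n$. We also describe the tangent dynamics on the whole of $J_q$, determine when $T^q$ is decomposable, and show that the expansion rates need not exist as limits. The same estimate implies that almost every rational map, for the bifurcation measure, is Collet--Eckmann.
\end{abstract}

\maketitle

\section*{Introduction}

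\subsection{Background}
Let $f$ be a holomorphic endomorphism of $\pk$ of algebraic degree $d\geq 2$, and let $\omega$ be the Fubini--Study form. The forms $d^{-n}(f^n)^*\omega$ converge to the \emph{Green current} $T$. This is a positive closed $(1,1)$ current with continuous potentials, whose support is the Julia set (see \cite{ds} for an account). The sets $J_q=\supp(T^q)$ form the \emph{Julia filtration}
$$J_1\supset J_2\supset\cdots\supset J_k .$$
Its last term is the support of the equilibrium measure $\mu=T^k$. By a theorem of Briend and Duval \cite{bd}, the Lyapunov exponents of $\mu$ are at least $\frac{\log d}{2}$. For $q<k$, the natural measure on $J_q$ is the trace measure $\sigma_{T^q}=T^q\wedge\omega^{k-q}$, which is not invariant in general.

It was once expected that $J_q\setminus J_{q+1}$ would be swept out, in a measurable sense, by disks of codimension $q$ along which the iterates are normal. Dujardin \cite{nonlam} showed that this fails already for $k=2$. The present paper is about the infinitesimal version of this picture, which turns out to be always correct.

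\subsection{The conjecture on Fatou directions}
The \emph{Fatou subspace} $\F_x\subset T_x\pk$ consists of the vectors $v$ such that $\limsup\frac1n\log\norm{df^n_x(v)}\leq 0$. The following statement was put forward in \cite{duj}.

\begin{conj}[Dujardin]\label{conj}
Let $1\leq q\leq k-1$. For $\sigma_{T^q}$-a.e. $x\in J_q\setminus J_{q+1}$, the subspace $\F_x$ has codimension $q$, and every $v\notin\F_x$ satisfies
$$\limsup_{n\cv\infty}\frac1n\log\norm{df_x^n(v)}\geq\frac{\log d}{2}.$$
\end{conj}

Dujardin also raised the possibility of having a liminf here. He attached to $T^q$ a measurable field of tangent spaces $\cT^q_x$, of dimension at least $k-q$ (see \S\ref{subs:proj}). The current is \emph{decomposable} at $x$ if this dimension equals $k-q$. He proved that $\cT^q_x\subset\F_x$ a.e. on $J_q\setminus J_{q+1}$, and he established the conjecture for $q=1$. For $q\geq2$ he obtained it under a hypothesis $(H_q)$ on the geometry of iterated linear subspaces, which he verified in basins of algebraic attractors.

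Later, De Th\'elin, Gauthier and Vigny \cite{dgv} refined the geometric method for $q=1$ and obtained a liminf, in the setting of marked points in algebraic families of rational maps. For invariant measures, bounds of this kind follow from the entropy inequalities of De Th\'elin \cite{dt}. To our knowledge, Conjecture \ref{conj} has remained open for $2\leq q\leq k-1$.

\subsection{Results and methods}
Our first theorem proves the conjecture for all $q$, with a liminf and with only a polynomial loss. In the next three statements, $\gamma>0$ is a constant depending only on $f$.

\begin{thm}\label{thm:main}
Let $1\leq q\leq k-1$. For $\sigma_{T^q}$-a.e. $x\in J_q\setminus J_{q+1}$, the subspace $\F_x$ has codimension $q$ and coincides with $\cT^q_x$. Moreover:
\begin{enumerate}[i.]
\item if $v\in\F_x$, then $\norm{df^n_x(v)}=O(n^{1/2+\e})$ for every $\e>0$;
\item if $v\notin\F_x$, then $\norm{df^n_x(v)}\geq n^{-\gamma}d^{n/2}$ for all large $n$. In particular
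$$\liminf_{n\cv\infty}\frac1n\log\norm{df_x^n(v)}\geq\frac{\log d}{2}.$$
\end{enumerate}
\end{thm}

The estimate in \emph{i.}, for vectors of $\cT^q_x$, comes from \cite{duj}; the new part is the lower bound. We show in Section \ref{sec:examples} that the rate $\frac{\log d}{2}$ is attained, that $n^{-\gamma}$ cannot be replaced by a positive constant, and that the liminf need not be a limit. So the literal analogue of the Oseledets theorem is false.

It can happen that $J_{q+1}$ has positive, or even full, $\sigma_{T^q}$-measure. Our second theorem makes no exclusion, and describes the tangent spaces to all the Green currents at once. Put $\sigma=\sum_{q=0}^k\sigma_{T^q}$, where $\sigma_{T^0}=\omega^k$, and let $\rho_q$ be the density of $\sigma_{T^q}$ with respect to $\sigma$.

\begin{thm}\label{thm:structure}
There is a sequence $n_j\cv\infty$ such that the following holds for $\sigma$-a.e. $x$. The set $\set{q:\rho_q(x)>0}$ is an interval of integers $[q^-,q^+]$, and there are subspaces $\cK_x\subset\cE_x\subset T_x\pk$, of respective codimensions $q^+$ and $q^-$, such that:
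\begin{enumerate}[i.]
\item $\cT^q_x=\cE_x$ for $q^-\leq q<q^+$, and $\cT^{q^+}_x=\cK_x$;
\item if $v\notin\cK_x$, then $\norm{df^n_x(v)}\geq n^{-\gamma}d^{n/2}$ for all large $n$;
\item if $v\in\cE_x$, then $\norm{df^n_x(v)}=O(n^{1/2+\e}d^{n/2})$ for every $\e>0$;
\item $d^{-n_j/2}\norm{df^{n_j}_x(v)}$ tends to $0$ if $v\in\cK_x$, and to $\infty$ if $v\notin\cE_x$.
\end{enumerate}
In particular, for $1\leq q\leq k-1$, the current $T^q$ is decomposable $\sigma_{T^q}$-a.e. if and only if $\sigma_{T^{q-1}}$ and $\sigma_{T^{q+1}}$ are mutually singular.
\end{thm}

Thus the vectors of $\cE_x\setminus\cK_x$ have a true Lyapunov exponent, equal to $\frac{\log d}{2}$. For the measure $\mu$, the link between minimal exponents and absolute continuity is known from the work of Berteloot and Dupont \cite{bdu}, Dujardin \cite{duj} and Tapiero \cite{tap}.

The expansion estimate also holds on every slice of $T^q$, with no genericity or algebraicity assumption. We write $s_1\geq s_2\geq\cdots$ for the singular values of a linear map.

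\begin{thm}\label{thm:slices}
Let $1\leq q\leq k$ and let $\Omega\subset\pk$ be open.
\begin{enumerate}[i.]
\item If $S$ is a positive closed current of bidimension $(q,q)$ in $\Omega$, then for $(T^q\wedge S)$-a.e. $x$ we have $s_q(df^n_x)\geq n^{-\gamma}d^{n/2}$ for all large $n$.
\item If $\Delta$ is a $q$-dimensional complex submanifold of $\Omega$, then for $(T^q\wedge[\Delta])$-a.e. $x$ and all large $n$, we have $\norm{df^n_x(v)}\geq n^{-\gamma}d^{n/2}\norm{v}$ for every $v\in T_x\Delta$.
\end{enumerate}
\end{thm}

Our estimates are local and apply equally to holomorphic families. This has the following consequence for the bifurcation measure $\mu_{\rm bif}$ of Bassanelli and Berteloot \cite{bb}, on the moduli space $\mathcal M_d$ of rational maps of degree $d\geq2$.

\begin{thm}\label{thm:ce}
For $\mu_{\rm bif}$-a.e. $[f]\in\mathcal M_d$, every critical point $c$ of $f$ satisfies
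$$\liminf_{n\cv\infty}\frac1n\log\norm{df^n_{f(c)}}\geq\frac{\log d}{2}.$$
In particular $f$ is a Collet--Eckmann map.
\end{thm}

The corresponding statement was known for harmonic measure in the unicritical family \cite{gs}, and for the trace measure of the bifurcation current of one marked critical point \cite{dgv}.

\medskip

The method does not involve the geometry of iterated subvarieties, and we neither use nor prove $(H_q)$. Put $\omega_n=d^{-n}(f^n)^*\omega$. It is obvious that $\omega_n^q$ has little mass where the $q$-th eigenvalue of $\omega_n$ is small. The difficulty is to transfer this fact to $T^q$, since the set in question oscillates more and more as $n$ grows. To do so, we view the graph of the rescaled differential of $f^n$ as a holomorphic map into a \emph{fixed} compact Grassmann bundle. A smooth function on this bundle pulls back to a test function whose complex Hessian has mass $O(d^n)$. The potentials of $T$ and $\omega_{n+m}$ differ by $O(d^{-n-m})$. Hence such a test function distinguishes $T^q$ from $\omega_{n+m}^q$ only up to $O(d^{-m})$, \emph{uniformly in $n$}. Finally $\omega_{n+m}\leq A^m\omega_n$ for a constant $A$, and it remains to choose $m$.

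The use of test functions with controlled $dd^c$ goes back to Dinh and Sibony \cite{ds}, and the balancing of two errors is in the spirit of \cite{dns}. Lifts to Grassmann bundles were used by Dinh \cite{dinh} in his study of woven currents.

\subsection{Outline}
Section \ref{sec:algebra} contains the linear algebra that we need. The comparison between $T^q$ and $\omega_{n+m}^q$ is carried out in Section \ref{sec:comparison}. Theorems \ref{thm:main}, \ref{thm:slices} and \ref{thm:ce} are proved in Section \ref{sec:expansion}, and Theorem \ref{thm:structure} in Section \ref{sec:tangent}. Section \ref{sec:examples} deals with sharpness.

\section{Preliminaries on positive covectors}\label{sec:algebra}

We work in $\cc^N$ with its standard K\"ahler form $\beta$, and $p$ always stands for $N-q$. Real $(1,1)$ covectors are identified with Hermitian operators, in such a way that $\beta$ corresponds to the identity $I$. The covector associated to $H$ is denoted by $\theta_H$.

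A $(q,q)$ covector is \emph{decomposable} if it equals $i\ell_1\wedge\overline\ell_1\wedge\cdots\wedge i\ell_q\wedge\overline\ell_q$ for independent linear forms $\ell_j$. Its \emph{kernel} is the $p$-dimensional space $\bigcap\ker\ell_j$. Sums of decomposable covectors are called \emph{strongly positive}, and inequalities between covectors or forms are meant in this sense. Such inequalities are preserved under products with strongly positive forms. See \cite[Chap. III]{dem} for details.

Given an orthonormal basis, we write $\beta=\sum\beta_j$ with $\beta_j$ a multiple of $idz_j\wedge d\overline z_j$. For $L\subset\set{1,\dots,N}$ we put $\beta_L=\bigwedge_{j\in L}\beta_j$.

\subsection{The mean projection}\label{subs:proj}
Let $\phi=\sum\phi_i$ be a sum of decomposable $(q,q)$ covectors, normalized by $\phi\wedge\beta^p=\beta^N$. Let $W_i$ be the kernel of $\phi_i$, and define $\lambda_i>0$ by $\phi_i\wedge\beta^p=\lambda_i\beta^N$. We put
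$$\Pi=\sum\lambda_i\,\mathrm{pr}_{W_i},$$
where $\mathrm{pr}$ denotes orthogonal projection. For $p\geq1$, restricting to each $W_i$ gives
\begin{equation}\label{eq:Pi}
p\,\phi\wedge\theta_H\wedge\beta^{p-1}=\tr(\Pi H)\,\beta^N\quad\text{for every Hermitian } H,
\end{equation}
so $\Pi$ depends only on $\phi$. For $p=0$ we have $\Pi=0$. Clearly $0\leq\Pi\leq I$, $\tr\Pi=p$, and
$$\ker(I-\Pi)=\bigcap W_i\ \subset\ \sum W_i=\im\Pi .$$
These two spaces coincide if and only if $\Pi$ is a projection. In that case they have dimension $p$ and $\phi$ is decomposable.

A strongly positive current is the product of its trace measure by a measurable field of such covectors $\phi$. Its tangent space in the sense of \cite{duj} is $\im\Pi$, which does not depend on the metric.

To test the operator $I-\Pi$, we associate to a Hermitian operator $P$ the $(p,p)$ covector
$$\eta_q(P)=(\tr P)\,\beta^p-p\,\theta_P\wedge\beta^{p-1}$$
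(simply $\tr P$ if $p=0$). By \eqref{eq:Pi},
\begin{equation}\label{eq:eta}
\phi\wedge\eta_q(P)=\tr\big((I-\Pi)P\big)\,\beta^N.
\end{equation}
If $P$ is diagonal with entries $P_j$, then
$$\eta_q(P)=p!\sum_{\abs L=p}\Big(\sum_{j\notin L}P_j\Big)\beta_L.$$
In particular $0\leq\eta_q(P)\leq q\beta^p$ when $0\leq P\leq I$.

\subsection{Pointwise inequalities}

\begin{lem}\label{lem:linear}
Let $H$ be a Hermitian operator with eigenvalues $h_1\geq\cdots\geq h_N>0$. Let $t>0$, $P=(I+tH)^{-1}$ and $1\leq q\leq N$. Then:
\begin{enumerate}[(a)]
\item $\theta_H^q\wedge\eta_q(P)\leq\frac qt\,\theta_H^{q-1}\wedge\beta^{p+1}$;
\item $\theta_H^q\leq q\,h_q\,\theta_H^{q-1}\wedge\beta$;
\item if $q<N$, then $h_{q+1}\,\theta_H^{q-1}\wedge\beta^p\leq C\,\theta_H^q\wedge\beta^{p-1}$, with $C$ depending only on $N$;
\item if $M\geq0$ is Hermitian and $v\neq0$, then
$\displaystyle\tr(MP)\geq\frac{\bra{Mv,v}}{\norm v^2+t\bra{Hv,v}}$.
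\end{enumerate}
\end{lem}

\begin{proof}
Diagonalize $H$. Write $h_L=\prod_{j\in L}h_j$, and let $e_j$ be the $j$-th elementary symmetric function.

(a) The coefficient of $\beta_1\wedge\cdots\wedge\beta_N$ on the left hand side is
$$q!\,p!\sum_{\abs L=q}\sum_{j\in L}\frac{h_L}{1+th_j}\leq\frac{q!\,p!}{t}\sum_{\abs L=q}\sum_{j\in L}h_{L\setminus\set j}=\frac{q!\,(p+1)!}{t}\,e_{q-1}(h).$$
The last expression is the coefficient on the right hand side.

(b) For $\abs L=q$, the coefficient of $\beta_L$ is $q!\,h_L$ on the left and $q!\,h_q\sum_{j\in L}h_{L\setminus\set j}$ on the right. Now $h_L\leq h_q\,h_{L\setminus\set{\max L}}$, because $\max L\geq q$.

(c) Fix $j$, and let $h'_1\geq\cdots\geq h'_{N-1}$ be the list of eigenvalues with $h_j$ removed. Up to numerical factors, the coefficients of $\bigwedge_{i\neq j}\beta_i$ on the two sides are $h_{q+1}e_{q-1}(h')$ and $e_q(h')$. Since $h'_q\geq h_{q+1}$, we have
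$$h_{q+1}e_{q-1}(h')\leq C\,h'_1\cdots h'_q\leq C\,e_q(h').$$

(d) By the Cauchy--Schwarz inequality, $\abs{\bra{w,v}}^2\leq\bra{Pw,w}\bra{P^{-1}v,v}$ for all $w$. This means that $P\geq vv^*/\bra{P^{-1}v,v}$. Pairing with $M$ gives the result.
\end{proof}

\section{A comparison principle for Green currents}\label{sec:comparison}

\subsection{The setting}\label{subs:setting}
Let $U\subset\cc^N$ be a ball. We are given a holomorphic family $(f_x)$ of endomorphisms of $\pk$ of degree $d\geq2$, and a holomorphic map $x\mapsto a(x)\in\pk$, both defined for $x$ in a neighborhood of $\overline U$. Our statements are local, so we may assume that they admit holomorphic lifts $F_x$ and $\tilde a$ to $\cc^{k+1}\setminus\set0$. Put
$$a_n(x)=f_x^n(a(x)),\qquad D_n=da_n,\qquad\omega_n=d^{-n}(\beta+a_n^*\omega).$$
We normalize $\beta=dd^c\norm x^2$ and $\omega=dd^c\log\norm Z$. The metric on $\pk$ is scaled so that $\omega_n$ corresponds to the operator
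$$H_n=d^{-n}(I+D_n^*D_n).$$
Its eigenvalues, in decreasing order, are $h_{j,n}=d^{-n}(1+s_j(D_n)^2)$.

We have $\omega_n=dd^cg_n$, where $g_n=d^{-n}\big(\norm x^2+\log\norm{F_x^n(\tilde a(x))}\big)$. Since $\log\norm{F_x(Z)}-d\log\norm Z$ is bounded, $g_n$ converges to a continuous psh function $g$, with
\begin{equation}\label{eq:speed}
\norm{g-g_n}_{L^\infty(U)}\leq Cd^{-n}.
\end{equation}
By the chain rule, there is a constant $A\geq1$ such that
\begin{equation}\label{eq:A}
\omega_{n+m}\leq A^m\omega_n\quad\text{for all }n,m\geq0.
\end{equation}
In this setting we put $T=dd^cg$ and $\sigma_q=T^q\wedge\beta^{N-q}$. We denote by $\Pi_q(x)$ the mean projection of $T^q$ at $x$, which is defined $\sigma_q$-a.e. Thus $\Pi_0=I$ and $\Pi_N=0$.

If $f_x=f$ does not depend on $x$, then $T$ is the pull-back by $a$ of the Green current of $f$, and one can take $A=\max(1,\norm{df}_\infty^2)$. \emph{The case of main interest is when, in addition, $N=k$ and $a$ is the inverse of a chart of $\pk$.} Then $D_n=df^n$, the measure $\sigma_q$ is equivalent to $\sigma_{T^q}$, and $\im\Pi_q(x)=\cT^q_x$.

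We use two standard facts about a positive closed current $S$ on $U$, whose mass is denoted by $\m(S)$ (see \cite[Chap. III, \S3]{dem}). First, the product $dd^cu_1\wedge\cdots\wedge dd^cu_j\wedge S$ is continuous under uniform convergence of the continuous psh functions $u_i$. Second, its mass on $U'\Subset U$ is at most $C\,\m(S)\prod\norm{u_i}_{L^\infty(U)}$; this is the Chern--Levine--Nirenberg inequality.

\subsection{Functions of the differential}
For $1\leq t\leq d^n$ we put
$$P_{n,t}(x)=(I+tH_n(x))^{-1}.$$
This is a smooth function on $U$ with values in the space $\mathrm{Herm}$ of Hermitian operators. It can be thought of as a projection onto the directions in which $H_n$ is smaller than $1/t$.

\begin{lem}\label{lem:hessian}
There are smooth psh functions $u_{n,t}$ on $U$, with $\abs{u_{n,t}}\leq Cd^n$, that have the following property. For every smooth real function $\xi$ on $\cc^N\times\mathrm{Herm}$, there is a constant $C_\xi$ such that
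$$\pm dd^c\big[\xi(x,P_{n,t}(x))\big]\leq C_\xi\,dd^cu_{n,t}\quad\text{on }U.$$
The constants $C$ and $C_\xi$ do not depend on $n$ or on $t\in[1,d^n]$.
\end{lem}

\begin{proof}
Let $\pi:X\cv\pk$ be the bundle of $N$-planes in the Hermitian vector bundle $\cc^N\oplus(\cc^N\oplus T\pk)$. It is a compact complex manifold. Let $\mathcal G$ be the tautological bundle on $X$. Let $\kappa$ be the $(1,1)$ form on $X$ given locally by $dd^c\log\norm s^2$, where $s$ is a nonvanishing holomorphic section of $\det\mathcal G$. On each fiber of $\pi$, this is the K\"ahler form induced by the Pl\"ucker embedding. Hence $\omega_X=\kappa+b\,\pi^*\omega$ is a K\"ahler form if the constant $b$ is large enough.

For $G\in X$, let $P(G)\in\mathrm{Herm}$ be the compression of the orthogonal projection $\mathrm{pr}_G$ to the first factor $\cc^N$. This is a smooth function on $X$. If $G$ is the graph of a linear map $B:\cc^N\cv\cc^N\oplus T_y\pk$, then $P(G)=(I+B^*B)^{-1}$.

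Let now $\Gamma(x)\in\pi^{-1}(a_n(x))$ be the graph of
$$B(x):v\longmapsto\sqrt{td^{-n}}\,\big(v,D_n(x)v\big).$$
The map $\Gamma:U\cv X$ is holomorphic. We have $B^*B=tH_n$, so $P_{n,t}=P\circ\Gamma$. If $(\epsilon_j)$ is the standard basis of $\cc^N$, then $\bigwedge_j(\epsilon_j,B\epsilon_j)$ is a nonvanishing holomorphic section of $\Gamma^*\det\mathcal G$, of squared norm $\det(I+B^*B)$. Therefore $\beta+\Gamma^*\omega_X=dd^cu_{n,t}$, where
$$u_{n,t}=\norm x^2+b\log\norm{F_x^n(\tilde a(x))}+\log\det(I+tH_n).$$
The second term is $O(d^n)$ by \eqref{eq:speed}. By \eqref{eq:A}, the third one lies between $0$ and $N\log(1+Cd^nA^n)$. Thus $\abs{u_{n,t}}\leq Cd^n$.

Finally, the function $(x,G)\mapsto\xi(x,P(G))$ is smooth near the compact set $\overline U\times X$, and it does not depend on $n$ or $t$. Its $dd^c$ lies between $\pm C_\xi(\beta+\omega_X)$ on this set. We conclude by pulling back under the holomorphic map $(\mathrm{id},\Gamma)$.
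\end{proof}

\subsection{The comparison}

\begin{prop}\label{prop:comparison}
Let $\xi$ be a smooth real function on $\cc^N\times\mathrm{Herm}$, vanishing when $x$ lies outside some $U'\Subset U$. Let $S$ be a positive closed current of bidimension $(q,q)$ on $U$. Then for all $n,m\geq0$ and $1\leq t\leq d^n$,
\begin{equation}\label{eq:comp1}
\abs{\int\xi(x,P_{n,t})\,(T^q-\omega_{n+m}^q)\wedge S}\leq C\,d^{-m}\,\m(S),
\end{equation}
where $C$ does not depend on $n$, $m$, $t$ or $S$. Likewise, if $\eta(x,P)$ is a smooth family of real $(p,p)$ covectors vanishing for $x\notin U'$, then
\begin{equation}\label{eq:comp2}
\abs{\int(T^q-\omega_{n+m}^q)\wedge\eta(x,P_{n,t})}\leq C\,d^{-m}.
\end{equation}
\end{prop}

\begin{proof}
There is nothing to prove if $q=0$. Otherwise let $\psi(x)=\xi(x,P_{n,t}(x))$ and
$$R=\sum_{j=0}^{q-1}T^j\wedge\omega_{n+m}^{q-1-j}\wedge S.$$
This is a positive closed current of bidimension $(1,1)$, and
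$$(T^q-\omega_{n+m}^q)\wedge S=dd^c\big((g-g_{n+m})R\big).$$
By \eqref{eq:speed} and Lemma \ref{lem:hessian}, the left hand side of \eqref{eq:comp1} equals
$$\abs{\int(g-g_{n+m})\,dd^c\psi\wedge R}\leq Cd^{-n-m}\int_{\overline{U'}}dd^cu_{n,t}\wedge R.$$
The functions $g$ and $g_{n+m}$ are uniformly bounded, and $\abs{u_{n,t}}\leq Cd^n$. By the Chern--Levine--Nirenberg inequality, the last integral is at most $Cd^n\m(S)$. This proves \eqref{eq:comp1}.

The space of real $(p,p)$ covectors has a basis $(S_j)$ of strongly positive ones, which we view as closed forms with constant coefficients. To get \eqref{eq:comp2}, write $\eta=\sum\xi_jS_j$ and apply \eqref{eq:comp1} to each term.
\end{proof}

\section{Expansion estimates}\label{sec:expansion}

We keep the setting of \S\ref{subs:setting}, and we put
$$\alpha=\frac{\log d}{\log(dA^N)}\in(0,1].$$
We also fix a number $\gamma>\frac1{2\alpha}$. For a constant family, $\alpha$ and $\gamma$ can be chosen to depend only on $f$ when $N\leq k$.

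\subsection{Transverse directions}
The next result is the central estimate of the paper.

\begin{thm}\label{thm:tail}
Let $1\leq q\leq N$ and $U'\Subset U$. There is a constant $C$ such that for all $n\geq0$ and $1\leq t\leq d^n$:
\begin{enumerate}[i.]
\item $\displaystyle\int_{U'}\tr\big((I-\Pi_q)P_{n,t}\big)\,\sigma_q\leq Ct^{-\alpha}$;
\item $(T^q\wedge S)\big(U'\cap\set{h_{q,n}\leq1/t}\big)\leq Ct^{-\alpha}\,\m(S)$ for every positive closed current $S$ of bidimension $(q,q)$ on $U$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\chi\geq0$ be a test function on $U$, equal to $1$ on $U'$. Let $m$ be the integer part of $\log t/\log(dA^N)$. Then
\begin{equation}\label{eq:m}
A^{mq}\,t^{-1}\leq d^{-m}\leq d\,t^{-\alpha}.
\end{equation}

For \emph{i.}, we use successively \eqref{eq:eta}, \eqref{eq:comp2}, \eqref{eq:A} and Lemma \ref{lem:linear}(a):
\begin{align*}
\int\chi\tr\big((I-\Pi_q)P_{n,t}\big)\,\sigma_q&=\int\chi\,T^q\wedge\eta_q(P_{n,t})\\
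&\leq Cd^{-m}+\int\chi\,\omega_{n+m}^q\wedge\eta_q(P_{n,t})\\
&\leq Cd^{-m}+A^{mq}\int\chi\,\omega_n^q\wedge\eta_q(P_{n,t})\\
&\leq Cd^{-m}+\frac{qA^{mq}}{t}\int\chi\,\omega_n^{q-1}\wedge\beta^{p+1}.
\end{align*}
The last integral is bounded independently of $n$, so \emph{i.} follows from \eqref{eq:m}.

For \emph{ii.}, let $\psi$ be the $(p+1)$-th elementary symmetric function of the eigenvalues $(1+th_{j,n})^{-1}$ of $P_{n,t}$. It is a polynomial in the entries of $P_{n,t}$. Any set of $p+1$ indices contains an index $j\leq q$, so $\psi\leq C/(th_{q,n})$. By Lemma \ref{lem:linear}(b), we get
$$\psi\,\omega_n^q\leq\frac Ct\,\omega_n^{q-1}\wedge\beta.$$
Together with \eqref{eq:comp1} and \eqref{eq:A}, this gives
$$\int\chi\psi\,T^q\wedge S\leq Cd^{-m}\m(S)+\frac{CA^{mq}}t\int\chi\,\omega_n^{q-1}\wedge\beta\wedge S\leq Ct^{-\alpha}\m(S),$$
where we used the Chern--Levine--Nirenberg inequality and \eqref{eq:m}. On the other hand, on the set $\set{h_{q,n}\leq1/t}$ we have $\psi\geq\prod_{j\geq q}(1+th_{j,n})^{-1}\geq2^{-p-1}$. The result follows.
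\end{proof}

\begin{cor}\label{cor:lower}
Let $1\leq q\leq N$.
\begin{enumerate}[i.]
\item For $\sigma_q$-a.e. $x$ and every $v\notin\ker(I-\Pi_q(x))$, we have $\norm{D_n(x)v}\geq n^{-\gamma}d^{n/2}$ for all large $n$.
\item Let $S$ be a positive closed current of bidimension $(q,q)$ on $U$. For $(T^q\wedge S)$-a.e. $x$, we have $s_q(D_n(x))\geq n^{-\gamma}d^{n/2}$ for all large $n$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose $\gamma'$ with $\frac1{2\alpha}<\gamma'<\gamma$, and put $t_n=n^{2\gamma'}$. Then $\sum t_n^{-\alpha}<\infty$ and $t_nd^{-n}\cv0$.

By Theorem \ref{thm:tail}\,\emph{i.}, the series $\sum_n\tr((I-\Pi_q)P_{n,t_n})$ converges $\sigma_q$-a.e. Let $x$ be a point where it converges, and let $v\notin\ker(I-\Pi_q(x))$, so that $\bra{(I-\Pi_q)v,v}>0$. By Lemma \ref{lem:linear}(d),
$$t_n\bra{H_nv,v}=t_nd^{-n}\big(\norm v^2+\norm{D_nv}^2\big)\longrightarrow\infty.$$
This proves \emph{i.}

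For \emph{ii.}, we may shrink $U$ so that $S$ has finite mass. By Theorem \ref{thm:tail}\,\emph{ii.} and the Borel--Cantelli lemma, for a.e. $x$ we have $1+s_q(D_n)^2>d^n/t_n$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slices}]
Apply Corollary \ref{cor:lower}\,\emph{ii.} to the constant family $f$. For the first assertion, let $a$ be the inverse of a chart. For the second, let $a$ be a local parametrization of $\Delta$, so that $N=q$, and take $S=1$. A change of metric multiplies singular values by bounded factors. These are absorbed by applying the corollary with a slightly smaller $\gamma$.
\end{proof}

\subsection{Tangent directions}
The following estimates are due to Dujardin \cite{duj}. We recall the short argument in our notation.

\begin{prop}\label{prop:upper}
Let $0\leq q\leq N-1$. For every test function $\chi$ on $U$,
\begin{equation}\label{eq:upper}
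\int\chi\tr(\Pi_qH_n)\,\sigma_q=p\int\chi\,\sigma_{q+1}+O(d^{-n}).
\end{equation}
For $\sigma_q$-a.e. $x$, every $v\in\im\Pi_q(x)$ and every $\e>0$, we have $\norm{D_nv}=O(n^{1/2+\e}d^{n/2})$. If moreover $x\notin\supp\sigma_{q+1}$, then $\norm{D_nv}=O(n^{1/2+\e})$.
\end{prop}

\begin{proof}
By \eqref{eq:Pi}, the difference between the two integral terms in \eqref{eq:upper} is
$$p\int\chi\,T^q\wedge(\omega_n-T)\wedge\beta^{p-1}=p\int(g_n-g)\,dd^c\chi\wedge T^q\wedge\beta^{p-1}=O(d^{-n}).$$
It follows that $\sum n^{-1-2\e}\tr(\Pi_qH_n)$ converges $\sigma_q$-a.e. Taking $\chi$ supported outside $\supp\sigma_{q+1}$, we see that $\sum n^{-1-2\e}d^n\tr(\Pi_qH_n)$ converges $\sigma_q$-a.e. outside this set. Finally, if $v\in\im\Pi_q(x)$, then $vv^*\leq c\,\Pi_q(x)$ for some $c=c(x,v)$. Hence
\begin{equation}\label{eq:v}
d^{-n}\norm{D_nv}^2\leq\bra{H_nv,v}\leq c\,\tr(\Pi_qH_n),
\end{equation}
and both estimates follow.
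\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work in a chart. Let $x\in J_q\setminus J_{q+1}$ be a point at which the conclusions of Corollary \ref{cor:lower}\,\emph{i.} and Proposition \ref{prop:upper} hold. Vectors in $\im\Pi_q(x)$ grow at most like $n^{1/2+\e}$. Vectors outside $\ker(I-\Pi_q(x))$ grow at least like $n^{-\gamma}d^{n/2}$. No vector can do both, so $\im\Pi_q(x)\subset\ker(I-\Pi_q(x))$. By \S\ref{subs:proj}, these two spaces are then equal and have dimension $k-q$. The two growth estimates show that this space is $\F_x$, and give \emph{i.} and \emph{ii.}
\end{proof}

\subsection{The bifurcation measure}
Here $k=1$. We pass from the derivative in parameter space to the derivative in phase space, as in \cite{dgv}.

\begin{prop}\label{prop:ce}
Let $S$ be a positive closed current of bidimension $(1,1)$ on $U$. For $(T\wedge S)$-a.e. $x$, either the orbit of $a(x)$ contains a critical point of $f_x$, or
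$$\liminf_{n\cv\infty}\ n^\gamma d^{-n/2}\norm{(df_x^n)_{a(x)}}>0.$$
\end{prop}

\begin{proof}
By Corollary \ref{cor:lower}\,\emph{ii.}, for a.e. $x$ we have $\norm{D_n}\geq n^{-\gamma}d^{n/2}$ for large $n$. Put $\delta_n=\norm{(df_x^n)_{a(x)}}$, assume that no $\delta_n$ vanishes, and let $\Sigma_n=\sum_{j=0}^n\delta_j^{-1}$. The chain rule gives $\norm{D_{n+1}}\leq\frac{\delta_{n+1}}{\delta_n}\norm{D_n}+C$. By induction, $\norm{D_n}\leq C\delta_n\Sigma_n$. Thus for large $n$,
$$\Sigma_n-\Sigma_{n-1}=\delta_n^{-1}\leq Cn^\gamma d^{-n/2}\,\Sigma_n.$$
Since $\sum n^\gamma d^{-n/2}<\infty$, the sequence $(\Sigma_n)$ is bounded. The same inequality then gives $\delta_n^{-1}=O(n^\gamma d^{-n/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ce}]
By definition $\mu_{\rm bif}=(dd^cL)^{2d-2}$, where $L$ is the Lyapunov exponent of the equilibrium measure. The function $L$ is continuous and psh, so $\mu_{\rm bif}$ gives no mass to proper analytic subsets \cite{bb}.

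Outside such a subset, $\mathcal M_d$ is locally parametrized by a family $(f_x)_{x\in U}$ with simple marked critical points $c_1,\dots,c_{2d-2}$. Let $T_i$ be the current of \S\ref{subs:setting} associated to the critical value $a(x)=f_x(c_i(x))$. By DeMarco's formula \cite{demarco}, $dd^cL$ is a positive multiple of $\sum T_i$. Also $T_i^2=0$, since $T_i$ is approximated, with uniformly convergent potentials, by multiples of forms pulled back from $\pp^1$. So $\mu_{\rm bif}$ is a multiple of $T_1\wedge\cdots\wedge T_{2d-2}$, and Proposition \ref{prop:ce} applies to each $T_i$ with $S=\bigwedge_{j\neq i}T_j$.

It remains to discard the maps for which some $f^n$, $n\geq1$, sends a critical point to a critical point. For each $n$ these form an algebraic subset of $\mathcal M_d$. This subset is proper, because it contains no Latt\`es map with four postcritical points, and such maps exist in every degree. Hence it is $\mu_{\rm bif}$-negligible.
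\end{proof}

\section{Tangent spaces to the Green currents}\label{sec:tangent}

In this section we prove Theorem \ref{thm:structure}. The argument works in the general setting of \S\ref{subs:setting}. Put $\sigma=\sum_{q=0}^N\sigma_q$, and let $Z_q$ be the Borel set where the density of $\sigma_q$ with respect to $\sigma$ is positive. We set $Z_{-1}=Z_{N+1}=\emptyset$. On $Z_q$ the measures $\sigma$ and $\sigma_q$ are equivalent. The expressions ``a.e.'' and ``in measure'' refer to $\sigma$, and $U'\Subset U$ is an arbitrary smaller ball.

\subsection{Passing to the limit in pointwise inequalities}
Absolute continuity is not preserved by weak limits. Nevertheless, Proposition \ref{prop:comparison} implies the following.

\begin{lem}\label{lem:domination}
Fix $t\geq1$ and integers $q,r\geq0$ with $q+r\in\set{N-1,N}$. Let $P\mapsto\eta(P)$ be a smooth family of real $(r,r)$ covectors such that $0\leq\eta(P)\leq C\beta^r$ for $0\leq P\leq I$. Assume that
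$$\omega_n^q\wedge\eta(P_{n,t})\leq R_n,$$
where the $R_n$ are positive forms converging weakly to a current $R$. Let $\theta$ be a bounded Borel field of positive covectors of bidegree $(N-q-r,N-q-r)$, vanishing outside $U'$, such that $R\wedge\theta=0$. Then
$$\int T^q\wedge\eta(P_{n,t})\wedge\theta\underset{n\cv\infty}{\longrightarrow}0.$$
\end{lem}

\begin{proof}
Write $T^q\wedge\eta(P_{n,t})=Y_n\sigma_q$, where the fields of covectors $Y_n$ are uniformly bounded. From any subsequence we can extract another one along which:
\begin{itemize}
\item[-] $Y_n$ converges to some $Y$ in the weak* topology of $L^\infty(\sigma_q)$;
\item[-] for every $m$, the forms $\omega_{n+m}^q\wedge\eta(P_{n,t})$ converge weakly to a positive current $V_m$.
\end{itemize}
It is enough to show that $\int Y\wedge\theta\,\sigma_q=0$.

Since $\omega_{n+m}^q\cv T^q$ as $n\cv\infty$, we have $V_m\leq C\,T^q\wedge\beta^r$. Hence $V_m=Y^{(m)}\sigma_q$, where $Y^{(m)}$ is bounded \emph{independently of $m$}. By \eqref{eq:A} we also have $V_m\leq A^{mq}R$, so $V_m\wedge\theta=0$.

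Now apply \eqref{eq:comp2} to the product of $\eta$ with a smooth test form, and let $n\cv\infty$. We find that $V_m\cv Y\sigma_q$ in the sense of currents as $m\cv\infty$. The $Y^{(m)}$ are uniformly bounded and test forms are dense in $L^1(\sigma_q)$, so $Y^{(m)}\cv Y$ in the weak* topology of $L^\infty(\sigma_q)$. We may therefore test against $\theta$, and we obtain $\int Y\wedge\theta\,\sigma_q=\lim_m\int V_m\wedge\theta=0$.
\end{proof}

\begin{lem}\label{lem:three}
Let $0\leq q\leq N$.
\begin{enumerate}[(a)]
\item On $Z_q\setminus Z_{q+1}$, the functions $\tr(\Pi_qH_n)$ tend to $0$ in measure.
\item On $U'\cap(Z_q\setminus Z_{q-1})$, the functions $\tr((I-\Pi_q)P_{n,1})$ tend to $0$ in measure.
\item Almost everywhere on $Z_{q-1}\cap Z_q\cap Z_{q+1}$, we have $\im\Pi_{q-1}\subset\im\Pi_q$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) This is trivial if $q=N$. Otherwise, let $y$ be a weak* cluster value of $\min(\tr(\Pi_qH_n),1)$ in $L^\infty(\sigma_q)$. By \eqref{eq:upper} we have $y\sigma_q\leq p\,\sigma_{q+1}$. So $y=0$ a.e. on $Z_q\setminus Z_{q+1}$, and (a) follows.

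(b) This is trivial if $q=0$. Otherwise, apply Lemma \ref{lem:domination} with $t=1$ and $\eta=\eta_q$. By Lemma \ref{lem:linear}(a) we can take $R_n=q\,\omega_n^{q-1}\wedge\beta^{p+1}$, so that $R=q\,\sigma_{q-1}$. Take for $\theta$ the indicator function of $U'\setminus Z_{q-1}$. The result then follows from \eqref{eq:eta}.

(c) Here $1\leq q\leq N-1$. Choose a smooth function $\zeta:\mathrm{Herm}\cv[0,1]$ which equals $1$ where the $(q+1)$-th smallest eigenvalue is at most $1/3$, and $0$ where it is at least $1/2$. Fix $t\geq2$. Then $\zeta(P_{n,t})=1$ if $h_{q+1,n}\geq2/t$, and $\zeta(P_{n,t})=0$ if $h_{q+1,n}\leq1/t$. By Lemma \ref{lem:linear}(c),
$$\omega_n^{q-1}\wedge\zeta(P_{n,t})\beta^p\leq Ct\,\omega_n^q\wedge\beta^{p-1},$$
and the right hand side converges to $R=Ct\,T^q\wedge\beta^{p-1}$.

Let $Q(x)$ be the orthogonal projection onto $\ker\Pi_q(x)$ if $x\in U'\cap Z_q$, and $Q(x)=0$ otherwise. By \eqref{eq:Pi}, $R\wedge\theta_Q=0$. Lemma \ref{lem:domination}, applied with $q-1$ in place of $q$, and \eqref{eq:Pi} now give
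$$\int\zeta(P_{n,t})\tr(\Pi_{q-1}Q)\,\sigma_{q-1}\longrightarrow0.$$
So $\zeta(P_{n,t})$ tends to $0$ in measure on the set $B=\set{x\in Z_{q-1}:\tr(\Pi_{q-1}Q)>0}$, which is contained in $U'$. By Theorem \ref{thm:tail}\,\emph{ii.}, applied to $T^{q+1}$ and $S=\beta^{p-1}$,
$$\sigma_{q+1}(B)\leq\limsup_{n\cv\infty}\,\sigma_{q+1}\big(U'\cap\set{h_{q+1,n}<2/t}\big)\leq Ct^{-\alpha}.$$
Since $t$ is arbitrary, $\sigma_{q+1}(B)=0$. Thus $\tr(\Pi_{q-1}Q)=0$ a.e. on $U'\cap Z_{q-1}\cap Z_q\cap Z_{q+1}$. This means that $\im\Pi_{q-1}$ is orthogonal to $\ker\Pi_q$, that is, contained in $\im\Pi_q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}
We cover $\pk$ by finitely many balls $U'$ as above, each lying in a chart. Choose $(n_j)$ so that, in all of them and for all $q$, the convergences in Lemma \ref{lem:three}(a) and (b) hold a.e. along $(n_j)$. We now argue in one such ball.

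\medskip

\noindent{\bf Step 1.} The set $\set{q:x\in Z_q}$ is an interval for a.e. $x$.

Let $q<r$ and $B=U'\cap(Z_q\setminus Z_{q+1})\cap Z_r$. Any subspace $W$ of dimension $N-q$ meets the span of the first $q+1$ eigenvectors of $H_n$ nontrivially. So $\tr(\mathrm{pr}_WH_n)\geq h_{q+1,n}$, and therefore
$$h_{r,n}\leq h_{q+1,n}\leq\tr(\Pi_qH_n)\quad\text{on }Z_q.$$
By Lemma \ref{lem:three}(a), $h_{r,n}$ tends to $0$ in measure on $B$. Theorem \ref{thm:tail}\,\emph{ii.}, with $S=\beta^{N-r}$, then gives $\sigma_r(B)\leq Ct^{-\alpha}$ for every $t$. Hence $B$ is negligible.

We denote the interval by $[q^-,q^+]$, and we put $\cE_x=\im\Pi_{q^-}(x)$ and $\cK_x=\im\Pi_{q^+}(x)$.

\medskip

\noindent{\bf Step 2.} The operator $\Pi_{q^+}$ is a projection a.e.

This is clear where $q^+=0$. Let $q\geq1$ and $\delta>0$, and let $B$ be the set of points of $U'\cap(Z_q\setminus Z_{q+1})$ at which $\Pi_q$ has an eigenvalue in $[\delta,1-\delta]$. A corresponding unit eigenvector $v$ satisfies $\delta\bra{H_nv,v}\leq\tr(\Pi_qH_n)$. By Lemma \ref{lem:linear}(d), on $B$ we have
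$$\tr\big((I-\Pi_q)P_{n,t}\big)\geq\frac{\delta}{1+t\delta^{-1}\tr(\Pi_qH_n)}.$$
For fixed $t$, the right hand side tends to $\delta$ a.e. on $B$ along $(n_j)$. By Theorem \ref{thm:tail}\,\emph{i.}, we get $\delta\,\sigma_q(B)\leq Ct^{-\alpha}$ for every $t$. So $B$ is negligible.

It follows that $\cK_x=\ker(I-\Pi_{q^+}(x))$, and that this space has codimension $q^+$.

\medskip

\noindent{\bf Step 3.} The operator $\Pi_{q^-}$ is a projection a.e., and $\im\Pi_q\subset\cE_x$ for $q^-\leq q\leq q^+$.

By Lemma \ref{lem:three}(b) and Lemma \ref{lem:linear}(d), for a.e. $x$ we have
\begin{equation}\label{eq:fast}
\bra{H_{n_j}v,v}\longrightarrow\infty\quad\text{for every }v\notin\ker(I-\Pi_{q^-}(x)).
\end{equation}
On the other hand, \eqref{eq:upper} and Fatou's lemma show that $\liminf_j\tr(\Pi_qH_{n_j})<\infty$ a.e. on $Z_q$. By \eqref{eq:v}, no vector of $\im\Pi_q(x)$ can satisfy $\bra{H_{n_j}v,v}\cv\infty$. Therefore
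$$\im\Pi_q(x)\subset\ker(I-\Pi_{q^-}(x))\quad\text{for }q^-\leq q\leq q^+.$$
The case $q=q^-$ shows that $\Pi_{q^-}(x)$ is a projection, so that $\cE_x=\ker(I-\Pi_{q^-}(x))$ has codimension $q^-$. The other cases give the announced inclusions, and in particular $\cK_x\subset\cE_x$.

\medskip

\noindent{\bf Step 4.} Conclusion.

By Lemma \ref{lem:three}(c) and induction, $\cE_x\subset\im\Pi_q(x)$ for $q^-\leq q<q^+$. With Step 3, this proves \emph{i.} Assertion \emph{ii.} follows from Step 2 and Corollary \ref{cor:lower}\,\emph{i.} for $q=q^+$. Assertion \emph{iii.} is Proposition \ref{prop:upper} for $q=q^-$. Assertion \emph{iv.} follows from Lemma \ref{lem:three}(a), \eqref{eq:v} and \eqref{eq:fast}.

Finally, by \emph{i.}, the current $T^q$ fails to be decomposable at a generic $x\in Z_q$ exactly when $q^-<q<q^+$. By Step 1, the set of such points is $Z_{q-1}\cap Z_{q+1}$, up to a null set. It is negligible if and only if $\sigma_{q-1}$ and $\sigma_{q+1}$ are mutually singular. \qed

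\begin{rmk}
Suppose that $T^{k-1}$ is not decomposable a.e. Then $q^+=k$ and $\dim\cE_x\geq2$ on a set of positive $\mu$-measure. So $T^{k-1}$ is decomposable a.e. as soon as $\mu$ has at most one Lyapunov exponent equal to $\frac{\log d}2$, counted with multiplicity. For $k=2$ this is in \cite{duj}.
\end{rmk}

\section{Examples and comments}\label{sec:examples}

\subsection{The rate of expansion}
Fix $1\leq q\leq k-1$. Let $\ell$ be a Latt\`es endomorphism of $\pp^q$ of degree $d$. All the Lyapunov exponents of its equilibrium measure $\mu_\ell$ equal $\frac{\log d}2$ (see \cite{bdu}). Let $L$ be a lift of $\ell$, with Green function $G_L$, and consider
$$f[Z:W_1:\cdots:W_{k-q}]=[L(Z):W_1^d:\cdots:W_{k-q}^d].$$
Let $\pi$ be the projection $[Z:W]\mapsto[Z]$, and let $\Omega=\set{G_L(Z)>\max_j\log\abs{W_j}}$.

On $\Omega$, the Green current of $f$ is the pull-back by $\pi$ of that of $\ell$. Thus $T^{q+1}=0$ and $T^q=\pi^*\mu_\ell$ there, and the image of $\sigma_{T^q}$ under $\pi$ is absolutely continuous with respect to $\mu_\ell$. Orbits in $\Omega$ converge to $\set{W=0}$ superexponentially fast, so
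$$\norm{df^n(v)}=(1+o(1))\norm{d\ell^n(d\pi(v))}+o(1).$$
Hence at $\sigma_{T^q}$-a.e. point of $\Omega$, every vector outside $\F_x=\ker d\pi$ has exponent exactly $\frac{\log d}2$.

Take now $q=1$. We have $\ell\circ\wp=\wp\circ\Lambda$, where $\Lambda$ is an affine map of degree $d$ on an elliptic curve and $\wp$ is a branched covering onto $\pp^1$. Then
$$\Vert d\ell^n_{\wp(z)}\Vert=d^{n/2}\,\frac{\norm{d\wp_{\Lambda^n(z)}}}{\norm{d\wp_z}}.$$
Almost every $\Lambda$-orbit is dense, and $\wp$ has critical points. So $\liminf d^{-n/2}\norm{df^n_x(v)}=0$ for $\sigma_T$-a.e. $x\in\Omega$ and every $v$. Thus the factor $n^{-\gamma}$ in Theorem \ref{thm:main} cannot be replaced by a positive constant, even one depending on $x$ and $v$.

\subsection{The limit need not exist}
Fatou components with non-convergent empirical measures were first constructed by Berger and Biebler \cite{bebi}. We use an explicit example from the introduction of the paper \cite{abt} by Astorg and Boc Thaler. It is a polynomial map $h$ of $\cc^2$, of degree $7$ and extending holomorphically to $\pp^2$, with the following property. There is a nonempty open set $\Omega\subset\cc^2$ such that, for every $y\in\Omega$, the measures $\frac1n\sum_{j<n}\delta_{h^j(y)}$ accumulate both on
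$$\tfrac23\delta_{(0,0)}+\tfrac13\delta_{(0,1)}\quad\text{and on}\quad\tfrac13\delta_{(0,0)}+\tfrac23\delta_{(0,1)}.$$

\begin{prop}\label{prop:nolimit}
There exist an endomorphism $f$ of $\pp^3$ and a set $B\subset J_1\setminus J_2$, with $\sigma_T(B)>0$, such that for every $x\in B$ the sequence $\frac1n\log\norm{df^n_x(v)}$ diverges for some $v\notin\F_x$.
\end{prop}

\begin{proof}
The orbits of points of $\Omega$ do not tend to infinity, so they stay in the filled Julia set $K$ of $h$, which is compact. Write $y=(z,w)$. Fix a real number $c>2$ such that $\abs{w-c}\geq1$ on $K$, and put $\varphi(y)=\log\abs{w-c}$. For every $y\in\Omega$, the limsup and the liminf of the Birkhoff averages of $\varphi$ differ by at least $\frac13\log\frac c{c-1}>0$.

For a large number $M$, consider
$$f(y,u)=\big(h(y),\,u^7+M(w-c)\big),$$
which extends holomorphically to $\pp^3$. We write $(y_n,u_n)=f^n(y,u)$. Let $B_0$ be the set of points of $\Omega\times\cc$ with bounded orbit, and let $B=B_0\cap J_1$.

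On $\Omega\times\cc$ we have $T=dd^cG$, where $G$ is the locally uniform limit of $7^{-n}\log^+\abs{u_n}$. Since $(dd^c\log^+\abs{u_n})^2=0$, we get $T^2=0$ there, so $B$ is disjoint from $J_2$. For each $y\in\Omega$, the function $G(y,\cdot)$ grows like $\log\abs u$ and is harmonic near the points with unbounded orbit. Its Laplacian is therefore a probability measure carried by $B_0$. Integrating in $y$, we find that $\sigma_T(B)=\sigma_T(B_0)>0$.

If $y\in K$ and $\abs u\geq M^{1/2}$, then $\abs{u^7+M(w-c)}\geq2\abs u$, provided $M$ is large. So for $x\in B$ we have $\abs{u_n}<M^{1/2}$ for all $n$. From $u_n^7=u_{n+1}-M(w_n-c)$ we deduce that
$$7\log\abs{u_n}=\log M+\varphi(y_n)+O(M^{-1/2}),$$
uniformly in $n$ and $x$. For $v=\partial/\partial u$ we have $df^n_x(v)=\big(\prod_{j<n}7u_j^6\big)\,\partial/\partial u$. In the Euclidean norm, which is equivalent to the Fubini--Study norm along bounded orbits, this gives
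$$\frac1n\log\norm{df^n_x(v)}=\log7+\frac67\log M+\frac6{7n}\sum_{j<n}\varphi(y_j)+O(M^{-1/2}).$$
If $M$ is large enough, this sequence is bounded below by a positive constant and does not converge.
\end{proof}

We do not know whether such behavior can occur in dimension $2$. We also make no claim about the optimal exponents in the polynomial factors of Theorem \ref{thm:main}.

\end{document}
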